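\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\p}{\partial}
\newcommand{\db}{\overline{\partial}}
\newcommand{\ddbar}{i\partial\overline{\partial}}
\newcommand{\bu}{\mathbf{u}}
\newcommand{\bx}{\mathbf{x}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mtheorem}{Main Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\begin{document}

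\title{The gravitational instantons that bubble off\\ from negative K\"ahler-Einstein surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a gravitational instanton, equipped with one of its parallel complex structures, bubbles off from K\"ahler-Einstein surfaces of general type of bounded volume if and only if its K\"ahler form is exact. Collapsing is allowed. Thus the types ALE, ALF, ALG, ALG$^*$ and ALH$^*$ all occur and the type ALH does not. Any finite list of exact gravitational instantons bubbles off from a single sequence of K\"ahler-Einstein metrics on a fixed smooth $4$-manifold.
\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

\subsection{Statement of the Main Theorem}

Let $X_i$ be a sequence of smooth compact complex surfaces with ample canonical bundle, and let $\omega_i$ be their K\"ahler-Einstein metrics of Ricci curvature $-1$ \cite{Aubin,Yau}. Assume that the volumes, or equivalently the numbers $K_{X_i}^2$, are bounded. This is automatic if the $X_i$ are all diffeomorphic. We call a complete non-flat K\"ahler surface $(Y,J,\omega)$ a \emph{bubble} of the sequence if there are points $x_i\in X_i$ and factors $\lambda_i\to\infty$ such that $(X_i,\lambda_i\omega_i,x_i)$ converges to $Y$ in the pointed smooth Cheeger-Gromov sense, together with the complex structures. We do not assume a lower bound on the volume of the unit ball about $x_i$. Our purpose is to decide which spaces are bubbles.

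Without collapsing, bubbles are ALE \cite{And,BKN}, and examples arise by smoothing orbifold points \cite{BR}. With collapsing, the candidates are the \emph{gravitational instantons}, i.e., the complete noncompact hyper-K\"ahler $4$-manifolds with curvature in $L^2$. By Sun-Zhang \cite{SZ}, the non-flat ones fall into six types: ALE, ALF, ALG, ALG$^*$, ALH and ALH$^*$. Fu-Hein-Jiang \cite{FHJ} showed that one ALH$^*$ space, the Tian-Yau metric \cite{TY} on the affine Fermat cubic, bubbles off at the tip of a cusp forming in a family of sextic surfaces. Li-Liu-Viaclovsky \cite{LLV} obtained Tian-Yau metrics as bubbles of Cheng-Yau metrics on noncompact domains, and Biquard-Guenancia \cite{BG} as bubbles of conical metrics. Mandel \cite{Mandel} constructed an incomplete K\"ahler-Einstein neck containing Taub-NUT regions. As far as we know, no ALF, ALG or ALG$^*$ space has been shown to bubble off from compact K\"ahler-Einstein surfaces of general type.

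\begin{mtheorem}
\begin{itemize}
\item[$(1)$] Every bubble is Ricci-flat, has curvature in $L^2$, and has an exact K\"ahler form.
\item[$(2)$] Conversely, let $Y_1,\ldots,Y_n$ be non-flat gravitational instantons, each equipped with a parallel complex structure whose K\"ahler form is exact. Then there is a sequence of mutually diffeomorphic compact K\"ahler-Einstein surfaces of Ricci curvature $-1$ of which every $Y_j$ is a bubble.
\end{itemize}
\end{mtheorem}

Part (1) is elementary, and the content of the theorem is part (2). Together they classify the simply connected bubbles, and more generally all bubbles with holonomy $SU(2)$: these are precisely the non-flat gravitational instantons with exact K\"ahler form.

An ALH space has no exact K\"ahler form. Each of the other five types has members that do. Examples are the Eguchi-Hanson space, the Taub-NUT and Atiyah-Hitchin spaces, the exact Tian-Yau metrics, and Hein's ALG and ALG$^*$ metrics \cite{Hein} on the complement of a fiber of type II$^*$ or I$_4^*$ in a rational elliptic surface. In the last two examples $H_2(Y,\R)$ is spanned by the elliptic fiber, so one takes any complex structure orthogonal to the elliptic one. The theorem produces the given metric itself, not just some metric of the same type or on the same complex surface.

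\subsection{Possible generalizations}

There are three things that we do not prove. First, we do not treat bubbles that are orbifolds or whose canonical bundle has nontrivial holonomy. We expect that finite quotients can be handled by an equivariant version of our argument. Second, we construct a degeneration for a given bubble, and we do not identify the bubbles of a given degeneration. Third, we obtain no rate of convergence. Most of the analysis is not specific to dimension $2$, but in higher dimensions there is no classification of the ends to start from.

\subsection{Outline of the proof}

Gravitational instantons are usually realized as bubbles by gluing, as in \cite{Foscolo,CVZ,HSVZ} for K3 surfaces and in \cite{FHJ,LLV}. We do not glue. Instead we keep the complex surface $Y$ fixed and compactify larger and larger pieces of it.

A proper holomorphic map $F:Y\to\C^m$ with algebraic image determines a complete K\"ahler-Einstein metric $\omega_F$ on the complement of the curves $\{F_j=\pm1\}$. The cusps of this metric can be closed by passing to branched covers, at a cost in volume that depends only on $m$ and on the degree of the image (Section \ref{ss:closing}). By a localized Schwarz lemma, $\omega_F$ is essentially determined on the polyhedron $\{\max|F_j|<1\}$ by the shape of this polyhedron (Section \ref{s:top}). We show in Section \ref{s:poly} that polyhedra of arbitrarily large size $R$, but of \emph{bounded degree}, can be given a prescribed shape. In the ALG and ALG$^*$ cases this uses holomorphic functions of exponential growth. As a result, the potential of $\omega_F$ is $C^0$ close to a model potential at scale $R$.

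The remaining problem is to descend from scale $R$ to scale $1$. The obstructions are the harmonic functions of degree at most $2$ on the tangent cone at infinity of $Y$. They are real obstructions. For example, ALG spaces of cone angle greater than $\pi$ come in two-parameter families with the same periods \cite[Thm F]{CV}, and these parameters correspond to two harmonic functions of subquadratic growth. In Section \ref{s:obstr} we kill the obstructions by varying the shape of the polyhedron and using the Brouwer degree. Only a small fixed accuracy is needed at scale $R$, which is why the volume stays bounded.

Several ingredients have precedents. The descent through scales by comparison with harmonic functions on a cone follows Sz\'ekelyhidi \cite{Sz} and Chiu-Sz\'ekelyhidi \cite{CS}, who work without collapsing. The Schwarz lemma of Cheng-Yau was localized for similar purposes in \cite{DFS}. H\"ormander's method was applied on ALH$^*$ ends in \cite{HSVZ2}, and Lemma \ref{l:alg} is a version of a criterion of Demailly \cite{Dem85}. In the ALH$^*$ case our model potential is the horn of \cite{FHJ}. For a different way of closing K\"ahler-Einstein cusps, by singular surfaces, see \cite{LLL}.

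\section{Building blocks of the construction}

We use the K\"ahler form $\frac i2\sum dz_j\wedge d\bar z_j$ on $\C^2$ and write $\Delta_\omega u={\rm tr}_\omega\ddbar u$. K\"ahler-Einstein always means ${\rm Ric}(\omega)=-\omega$. Two standard tools will be used repeatedly.

\emph{H\"ormander's theorem} \cite[Ch VIII]{Dem}. Let $\varphi$ be psh on a hyper-K\"ahler surface that is complete or weakly pseudoconvex, and let $\alpha$ be a $\db$-closed $(0,1)$-form. Then $\alpha=\db v$ with
\[
\int|v|^2e^{-\varphi}\leq C\int|\alpha|^2_{\ddbar\varphi}e^{-\varphi},
\]
provided that the right-hand side is finite.

\emph{Savin's theorem} \cite{Savin}. On a K\"ahler ball with smoothly bounded geometry, suppose that $(\omega+\ddbar u)^2=e^{\lambda u+f}\omega^2$ with $\omega+\ddbar u>0$ and $0\leq\lambda\leq2$. If $\|u\|_{C^0}+\|f\|_{C^1}$ is sufficiently small, then a constant times this quantity bounds $\|u\|_{C^{2,1/2}}$ on a smaller ball. (One first subtracts a small local solution given by the implicit function theorem.)

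\subsection{The ends of exact gravitational instantons}\label{ss:ends}

Until Section \ref{ss:final}, $(Y,J,\omega)$ is a non-flat gravitational instanton with $\omega$ exact. We are free to rescale $\omega$ and to replace $J$ by $-J$. By \cite[Thm 1.2]{SZ}, the hyper-K\"ahler structure of $Y$ converges to a model end at a polynomial rate, with all derivatives. Let $J_0$ be the model complex structure corresponding to $J$. In each case we describe a projection $\mu$ of the end onto the tangent cone at infinity $\cC$. The vertex of $\cC$ is denoted by $o$ and its radius function by $r$.

\emph{ALH.} The model is a flat $\R^+\times T^3$. Each of its K\"ahler forms restricts to a nonzero class on $T^3$. So this type does not occur.

\emph{ALE.} Here $\cC=\C^2/\Gamma$, and the error is $O(r^{-4})$ \cite{BKN}.

\emph{ALF.} The model is a Gibbons-Hawking metric $V|d\bx|^2+V^{-1}\theta^2$ with circles of period $2\pi$. We write $\mu=\bx=(x,w)\in\R\times\C$, where $w$ is $J_0$-holomorphic. In type $A$, the space $Y$ is itself a Gibbons-Hawking space with $V=1+\frac12\sum|\bx-\bx_j|^{-1}$ \cite{Minerbe}. The periods of $\omega$ are multiples of the differences of the $x$-coordinates of the $\bx_j$, so we may assume that $\bx_j=(0,w_j)$. In type $D$, the model has $V=1+\frac{m}{2r}$ with $m\in\mathbb Z$ and is divided by an involution covering $\bx\mapsto-\bx$. The error is $O(r^{-3})$ by \cite[Thm 1.1]{CC2} and its proof.

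\emph{ALG and ALG$^*$.} We use the models of \cite[Section 2]{CV}. They are bundles of $2$-tori that are holomorphic for one complex structure. Integrating $\omega$ over a torus shows that $J$ is orthogonal to this complex structure. Over any sector of the base we then have $J_0$-holomorphic coordinates
\[
\zeta_j=x_j+i\vartheta_j,\qquad \vartheta_j\in\R/2\pi\mathbb Z\qquad(j=1,2),
\]
where $x_1,x_2$ are functions on the base that are determined up to integral linear transformations. In the ALG case the model is flat, $x_1,x_2$ are linear, and $\cC$ has angle $2\pi\beta$ with $\beta\in\{\frac16,\frac14,\frac13,\frac12,\frac23,\frac34,\frac56\}$.

In the ALG$^*$ case the model is a $\mathbb Z_2$-quotient of
\[
V(|d\bu|^2+d\theta_2^2)+V^{-1}\Theta^2,\qquad V=\kappa_0+\tfrac\nu\pi\log|\bu|,\qquad \Theta=\tfrac\nu\pi(d\theta_3-\theta_2\,d\theta_1),
\]
where $\bu\in\C$ and $\theta_1-\arg\bu$ is constant. After rotating $\bu$, the model K\"ahler form is $d\Re\bu\wedge\Theta+Vd\Im\bu\wedge d\theta_2$. For a suitable constant $\kappa_1\in\C$,
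\begin{equation}\label{eq:zeta}
\zeta_1=\Im\bu+i\theta_2,\qquad \zeta_2=\Re\left(\bu\left(\kappa_1+\tfrac\nu\pi\log\bu\right)\right)+\tfrac{i\nu}\pi(\theta_3-\theta_1\theta_2).
\end{equation}
In these coordinates the metric is $V|d\zeta_1|^2+V^{-1}|d\zeta_2+\frac\nu\pi\theta_1d\zeta_1|^2$. The base is the complement of a compact set in the half-plane $\{x_1\geq0\}$, whose two sides are glued by $(x_1,x_2)\sim(-x_1,-x_2+\nu x_1)$. We set $\mu=V^{1/2}\bu\in\cC=\C/\pm1$.

\emph{ALH$^*$.} The cross-section is a circle bundle over an elliptic curve. Integrating $\omega$ over the $2$-tori in it shows that the model of $\omega$ is the Calabi ansatz $\ddbar q$, where $q=const\cdot t^{3/2}$ and $e^{-t}$ is the squared norm on a line bundle. By \cite{HSVZ2}, $Y=\overline Y\setminus\{S=0\}$, where $\overline Y$ is a weak del Pezzo surface, $S$ is an anticanonical section and $t=-\log|S|^2+O(1)$. Since $Y$ contains no compact curves, $\overline Y$ is del Pezzo. We set $\mu=(2q/3)^{1/2}\in\cC=[0,\infty)$.

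\medskip
Extend $\mu$ to a continuous proper map $Y\to\cC$, and write $r$ also for a smooth positive function on $Y$ that equals $r\circ\mu$ on the end. For $R\gg1$ put
\[
\mu_R:=R^{-1}\mu,\qquad \omega_R:=R^{-2}\omega,\qquad B_\rho:=\{r\leq\rho R\}\subset Y.
\]
The formulas above give the following property.

\begin{itemize}
\item[(A)] Over compact subsets of $\cC\setminus\{o\}$, as $R\to\infty$, the $\omega_R$-diameters of the fibers of $\mu_R$ go to zero, and local universal covers of $(Y,J,\omega_R,\mu_R)$ converge smoothly to the local model in Table \ref{tab}.
\end{itemize}

\begin{table}[ht]
\caption{Cones, local models, potentials and obstructions.}\label{tab}
\begin{tabular}{|l|l|l|l|l|}\hline
Type & $\cC$ & Local model & $q$ & Degrees in $\cH$\\\hline
ALE & $\C^2/\Gamma$ & $\C^2$ & $r^2/2$ & $2$ or none\\\hline
ALF, $A$ & $\R\times\C$ & $\C^2$, $(\zeta,w)\mapsto(\Re\zeta,w)$ & $x^2+|w|^2/2$ & $1,2$\\\hline
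ALF, $D$ & $(\R\times\C)/\pm1$ & $\C^2$, $(\zeta,w)\mapsto(\Re\zeta,w)$ & $x^2+|w|^2/2$ & $2$\\\hline
ALG & angle $2\pi\beta$ & $\C^2$, $\zeta\mapsto\Re\zeta$ & $r^2$ & $1/\beta$ if $\beta\geq1/2$\\\hline
ALG$^*$ & $\R^2/\pm1$ & $\C^2$, $\zeta\mapsto\Re\zeta$ & $r^2$ & $2$\\\hline
ALH$^*$ & $[0,\infty)$ & Calabi ansatz & $3r^2/2$ & none\\\hline
\end{tabular}
\end{table}

For a function on $\cC\setminus\{o\}$ we compute $\ddbar$ on the local model, whose K\"ahler form is $\omega_\cC=\ddbar q$. The \emph{obstruction space} $\cH$ is the span of the homogeneous harmonic functions on $\cC$ with degree in $(0,2]$, except that $\cH:=0$ in the ALH$^*$ case. If $\dim\cC\geq2$, then no degree lies in $(2,\frac94]$, so separation of variables gives:

\begin{itemize}
\item[(L)] A harmonic function on $\cC\setminus\{o\}$ that is bounded near $o$ and is $O(r^{9/4})$ at infinity lies in $\R\oplus\cH$.
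\end{itemize}

For a function $h$ on $\cC$, let $P_\sigma h\in\cH$ be the $L^2$ projection of $h|_{\{r=\sigma\}}$, viewed as a function on the link, onto the restriction of $\cH$ to the link. For a function on $Y$ we define $P_\sigma$ in the same way after averaging over the fibers of $\mu_R$.

\subsection{K\"ahler potentials}

Fix a base point $y_0$ in the compact part of $Y$.

\begin{lemma}\label{l:pot}
$Y$ is Stein. It has a smooth exhaustion $\phi_0$ that equals $q\circ\mu$ near infinity and satisfies $C^{-1}\omega\leq\ddbar\phi_0\leq C\omega$. There are functions $\phi_R$ with $\ddbar\phi_R=\omega$ and $\phi_R(y_0)=0$ such that the following hold on $B_\rho$, for every fixed $\rho$, as $R\to\infty$. The function $R^{-2}(\phi_R-\phi_0)$ goes to zero uniformly, and smoothly on local covers away from $o$. Moreover, $|\nabla\phi_R|_\omega\leq C_\rho R$.
\end{lemma}

\begin{proof}
By (A), $\omega-\ddbar(q\circ\mu)\to0$ at infinity, so $Y$ is $1$-convex. Since $\omega$ is exact, $Y$ has no compact curves, so it is Stein. Any exhaustion that is strictly psh near infinity can then be made strictly psh by changing it on a compact set. This gives $\phi_0$.

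The form $\gamma:=\omega-\ddbar\phi_0$ is exact and goes to zero at infinity. On each model end the metric is uniformly equivalent to $dr^2+g_r$, where $g_s\leq C(r/s)^{2/3}g_r$ for $s\leq r$. Radial integration therefore gives a global primitive $\alpha$ of $\gamma$ with
\[
|\alpha|\leq Cr^{1/3}\Big(1+\int_1^r s^{-1/3}\sup\nolimits_{\{r=s\}}|\gamma|\,ds\Big)=o(r).
\]
Solve $\db v=\alpha^{0,1}$ with the weight $R^{-2}\phi_0$. Then $\gamma=\ddbar(2\Im v)$, and the mean square of $R^{-2}v$ over $B_\rho$ goes to zero. The $\omega_R$-Laplacian of $2R^{-2}\Im v$ is ${\rm tr}_\omega\gamma$, whose $L^p$ mean over $B_\rho$ goes to zero for all $p<\infty$. Since ${\rm Ric}=0$, Moser iteration shows that $R^{-2}\Im v\to0$ uniformly on $B_\rho$. Put $\phi_R:=\phi_0+2\Im v+const$. Smooth convergence follows from Schauder estimates, and the gradient bound follows from the Cheng-Yau estimate \cite{CY} for $\Delta_\omega\phi_R=2$.
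\end{proof}

\subsection{Model K\"ahler-Einstein metrics and their deformations}\label{ss:models}

\begin{lemma}\label{l:model}
For $a$ in a small ball about $0$ in $\cH$ there are bounded convex neighborhoods $U_a$ of $o$ in $\cC$ and exhaustions $\Psi_a$ of $U_a$, depending smoothly on $a$, with the following properties. We write $U=U_0$ and $\Psi=\Psi_0$.
\begin{itemize}
\item[$(1)$] $(\ddbar\Psi)^2=e^\Psi\omega_\cC^2$, and $\Psi-q=O(r^4)$ at $o$ with all derivatives.
\item[$(2)$] $\Psi_a$ is strictly psh, equals $\Psi$ on a fixed neighborhood of $o$, and satisfies
\[
|\p\Psi_a|_{\ddbar\Psi_a}\leq C,\qquad \left|\log\left((\ddbar\Psi_a)^2/\omega_\cC^2\right)-\Psi_a\right|\leq C|a|.
\]
\item[$(3)$] Let $\cH\neq0$, $L:=\Delta_{\ddbar\Psi}-1$ and $\dot\Psi_a:=\frac{d}{ds}|_{s=0}\Psi_{sa}$. There is a unique solution of $Lh_a=0$ on $U\setminus\{o\}$ such that $h_a-\dot\Psi_a$ is bounded. It goes to zero at $o$, and it is $O(r^{9/4})$ only if $a=0$. There is a $\sigma_0>0$ such that the linear map $a\mapsto P_\sigma h_a$ is invertible for all $\sigma\in(0,\sigma_0]$.
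\end{itemize}
If $\cH=0$ we put $h_0:=0$ and take any small $\sigma_0$.
\end{lemma}

\begin{proof}
\emph{Uniqueness in $(3)$.} The function $b:=\Psi+\chi\log\log(1/r)+C$, where $\chi$ is a cutoff function near $o$, goes to $+\infty$ at $o$ and at $\p U$. Since $\dim\cC\geq2$, it satisfies $Lb<0$ for $C$ large. Comparison with $\pm\epsilon b$ shows that bounded solutions of $Lh=0$ vanish.

\emph{ALE, ALG and ALH$^*$.} Here $|\p q|^2=\kappa q$ with $\kappa=1,2,3$ respectively. So $\Psi=f(q)$ solves the equation in (1) if
\[
f'(f'+\kappa qf'')=e^f.
\]
Let $f$ be the solution that is analytic at $0$ with $f(0)=0$ and $f'(0)=1$. From $(q^{3/\kappa}f'^3)'=\frac3\kappa q^{3/\kappa-1}(e^f)'$ one sees that $f$ blows up at some finite $q_1$, where $f'^3\sim const\cdot e^f$ and $f''\sim f'^2/3$.

Let $a(\theta)$ be the restriction of $a\in\cH$ to the link. Let $\chi(r)$ be $0$ near $o$ and $1$ near $\p U$, and put
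\[
q_a:=q\,(1+\chi(r)a(\theta))^2,\qquad U_a:=\{q_a<q_1\},\qquad \Psi_a:=f(q_a).
\]
Near the boundary,
\[
(\ddbar\Psi_a)^2=f'^2(\ddbar q_a)^2+2f'f''\,i\p q_a\wedge\db q_a\wedge\ddbar q_a.
\]
Both terms are positive and differ from the corresponding terms in the ODE by factors $1+O(|a|)$. This gives (2). In particular $L\dot\Psi_a$ is bounded.

For (3), take $a$ in an irreducible summand of $\cH$, of degree $d$, under $U(2)$ or under the rotations of $\cC$. Then $L$ acts on functions $H(r)a(\theta)$ as an ordinary differential operator. It has a regular singular point at $r=0$, where one exponent is $d$ and the other is negative. Solving Dirichlet problems on annuli and using the maximum principle, we obtain a solution $h_a=H(r)a(\theta)$ with $h_a-\dot\Psi_a$ bounded. Since $\dot\Psi_a=2qf'\chi\,a(\theta)$ is unbounded, $H\not\equiv0$. Since $H$ is bounded at $0$, we get $H\sim cr^d$ with $c\neq0$. This proves (3).

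\emph{ALF and ALG$^*$.} We use products of hyperbolic metrics. If $\tau$ is a local biholomorphism of the model, then $\Psi\circ\tau+\log|\det D\tau|^2$ again solves the equation in (1). We let $\Psi_a$ be this function for $\tau=\tau_a$ as below, interpolated to $\Psi$ near $o$. Then (2) holds, and $h_a$ is the derivative of the exact solutions with respect to $a$.

In the ALF case we take
\begin{gather*}
\Psi=-2\log\cos x-2\log(1-|w|^2/4),\qquad U=\{|x|<\pi/2,\ |w|<2\},\\
\tau_a(\zeta,w)=((1+a_1)\zeta+a_0+a_2w,\ Q_a(w)),\qquad Q_a(w)=(1-a_1)w+a_3w^2+a_4w^3.
\end{gather*}
Here $a_0,a_1\in\R$ and $a_2,a_3,a_4\in\C$, with $a_0=a_3=0$ in type $D$. The domain $U_a$ is the component of $\tau_a^{-1}(U)$ containing $o$. We find
\[
h_a=2a_0x+4\Re(a_3w)+a_1(2x^2-|w|^2)+2x\Re(a_2w)+6\Re(a_4w^2)+O(|a|r^3).
\]
The polynomial on the right is the general element of $\cH$, and we identify it with $a$.

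In the ALG$^*$ case let $(p_1,p_2)$ be the imaginary and real parts on $\cC=\C/\pm1$. We take
\[
\Psi=-2\log\cos p_1-2\log\cos p_2,\qquad \tau_a(p)=((1+a_1)p_1,\ (1-a_1)(p_2+a_2p_1)),
\]
extended complex linearly, with $a_1,a_2\in\R$. Then $U_a=\tau_a^{-1}((-\frac\pi2,\frac\pi2)^2)$ and
\[
h_a=2a_1(p_1^2-p_2^2)+2a_2p_1p_2+O(|a|r^4).
\]
In both cases (3) follows from the expansion.
\end{proof}

\subsection{Closing cusps with bounded volume}\label{ss:closing}

Let $\Sigma:=\C\setminus\{\pm1\}$, with its hyperbolic metric $\omega_\Sigma$.

\begin{definition}
A holomorphic map $F:Y\to\C^m$ has \emph{complexity at most $D$} if it is proper and generically injective, its image is an algebraic surface of degree at most $D$, and at most $D$ of its components are nonzero. We write $\|F\|:=\max|F_j|$ and $Z_F:=F^{-1}(\Sigma^m)$, and we always assume that $Z_F\neq\emptyset$.
\end{definition}

\begin{proposition}\label{p:close}
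Let $F$ have complexity at most $D$.
\begin{itemize}
\item[$(1)$] $Z_F$ has a unique complete K\"ahler-Einstein metric $\omega_F$, and $\omega_F\geq F_j^*\omega_\Sigma$ for all $j$.
\item[$(2)$] If maps $F^k$ of finite complexity converge to $F$ locally uniformly, then $\omega_{F^k}\to\omega_F$ in $C^\infty_{loc}(Z_F)$.
\item[$(3)$] Given $n$ such maps, on surfaces $Y_1,\ldots,Y_n$, there is a sequence of connected compact K\"ahler-Einstein surfaces, with $K^2$ bounded in terms of $n$ and $D$, that has each of the $n$ spaces $(Z_F,\omega_F)$ as a pointed smooth limit, complex structures included.
\end{itemize}
\end{proposition}

\begin{proof}
We start with a compactness statement.

\begin{claim}\label{c:cpt}
Let $(X_k,\omega_k)$ be complete K\"ahler-Einstein surfaces that contain open sets exhausting $Z_F$. For each $j$, suppose that we have holomorphic maps from $X_k$ to hyperbolic curves $S_{j,k}$. Suppose that the $S_{j,k}$ contain open sets exhausting $\Sigma$ on which their metrics converge to $\omega_\Sigma$, and that under these identifications the maps converge locally uniformly to $F_j$. Then $\omega_k$ converges in $C^\infty_{loc}(Z_F)$ to a metric as in (1).
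\end{claim}

\noindent\emph{Proof of Claim \ref{c:cpt}.} By Yau's Schwarz lemma \cite{YauS}, the maps $X_k\to S_{j,k}$ do not increase lengths. The map $F:Z_F\to\Sigma^m$ is proper and $\Sigma$ is complete. So, for fixed $y$ and $d$, the balls $B_{\omega_k}(y,d)$ stay in a fixed compact subset of $Z_F$. The gradient estimate \cite{CY}, applied to holomorphic functions on the Stein manifold $Y$, now bounds $\omega_k$ locally from below. Comparison with the Bergman metrics of coordinate balls bounds $\omega_k^2$ locally from above. Thus we have local $C^2$ estimates, and hence smooth subsequential limits. Every limit dominates the forms $F_j^*\omega_\Sigma$, so it is complete. Complete K\"ahler-Einstein metrics are unique by \cite{YauS}, so the whole sequence converges.\hfill$\Box$

\smallskip
Now drop the zero components of $F$. Since $Y$ is Stein, $F$ is finite, so $Y$ is the normalization of $F(Y)$. Choose a smooth projective compactification $\overline Y$ on which every $F_j$ extends to a morphism to $\PP^1$. Choose a very ample divisor $H=\{s=0\}$ with support $\overline Y\setminus Y$ such that $K_{\overline Y}+H$ is ample. Both can be obtained by normalizing the closure of $F(Y)$ in $\PP^m$, blowing up points at infinity, and subtracting an exceptional divisor from a large multiple of the hyperplane at infinity. Surfaces of bounded degree in $\PP^m$ form a bounded family. By Noetherian induction on its base, our choices can be made within finitely many algebraic families, depending only on $D$.

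Let $S_{j,k}\to\PP^1$ be the double cover branched at six general points that converge in pairs to $1,-1,\infty$ as $k\to\infty$. These curves converge to a stable curve consisting of two copies of $\PP^1$. So, on either sheet, their hyperbolic metrics converge to $\omega_\Sigma$. Pull these covers back to $\overline Y$ by the $F_j$. Also take the double cover of $\overline Y$ branched along a general curve $\{s_k=0\}\in|2H|$, where $s_k\to s^2$. Let $X_k$ be the fiber product of all these covers.

By Bertini's theorem the branch divisor has simple normal crossings, so $X_k$ is smooth. Its canonical bundle is the pullback of
\[
K_{\overline Y}+H+3\sum F_j^*\mathcal O(1).
\]
This is ample, and $K_{X_k}^2$ is bounded in terms of $D$. The branch sections converge to squares of sections without zeros on $Z_F$. Hence $X_k\to\overline Y$ is a trivial cover over any given relatively compact open subset of $Z_F$ if $k$ is large. We choose a sheet and keep the component of $X_k$ containing it. Claim \ref{c:cpt} gives (1), and (3) for $n=1$. Applied to $X_k=Z_{F^k}$, it also gives (2).

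For $n>1$, fix $k$ and let $X^1,\ldots,X^n$ be the surfaces just constructed. Each contains a copy of a large compact subset $K^l$ of the corresponding $Z_F$. The section $s$ and two general sections of $H$ give a finite map $X^l\to\PP^2$ that sends $K^l$ into $\C^2$. Compose this map with $z\mapsto\epsilon z+z_l$ for some $z_l\in\C^2$. As $\epsilon\to0$, the image of $K^l$ shrinks to $z_l$, and the branch curve converges into the union of the line at infinity and finitely many lines through $z_l$. If the $z_l$ are general and $\epsilon$ is small, then $X^{l'}\to\PP^2$ is therefore a trivial cover near the image of $K^l$ for all $l'\neq l$.

After small general projective transformations, $X:=X^1\times_{\PP^2}\cdots\times_{\PP^2}X^n$ is smooth by Kleiman's transversality theorem and connected by the Fulton-Hansen theorem \cite{FH}. Its canonical bundle $\sum K_{X^l}-(n-1)K_{\PP^2}$ is ample, with bounded square. It contains a copy of each $K^l$ and maps to all the curves $S_{j,k}$. So Claim \ref{c:cpt} applies for each $l$.
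\end{proof}

\section{Large analytic polyhedra of bounded degree}\label{s:poly}

The goal of this section is the following result.

\begin{proposition}\label{p:poly}
For every small $\epsilon>0$ there is a $D$ with the following property. For all sufficiently large $R$ there are maps $F_a:Y\to\C^m$ of complexity at most $D$, depending continuously on $a$, such that
\begin{equation}\label{eq:poly}
\|F_a\|<1\ \text{ on }\ \mu_R^{-1}((1-\epsilon)\overline U_a),\qquad \|F_a\|>1/\epsilon\ \text{ on }\ \mu_R^{-1}((1+\epsilon)\p U_a).
\end{equation}
\end{proposition}

The number $m$ may depend on $R$. The point is that $D$ does not.

\subsection{A criterion for algebraicity}

For an exhaustion $\varphi$ of $Y$ we put
\[
A_k(\varphi):=\{f\in\mathcal O(Y):\log|f|\leq k\varphi+O(1)\},\qquad A(\varphi):=\bigcup\nolimits_kA_k(\varphi).
\]

\begin{lemma}\label{l:alg}
Let $\varphi$ be a smooth psh exhaustion with $0<M:=\int_Y(\ddbar\varphi)^2<\infty$.
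\begin{itemize}
\item[$(1)$] $\dim A_k(\varphi)=O(k^2)$.
\item[$(2)$] If $F:Y\to\C^m$ is proper with components in $A_k(\varphi)$, then $F(Y)$ is an algebraic surface of degree at most $Ck^2M$, where $C$ is universal.
\item[$(3)$] Let $Y$ be ALE or ALF, and let $\varphi$ be strictly psh with bounded gradient. If there is a proper map with components in $A(\varphi)$, then there is one that is also generically injective.
\end{itemize}
\end{lemma}

\begin{proof}
If $u\leq k\varphi+O(1)$ is psh and $\Xi$ is a smooth closed semipositive $(1,1)$-form, then
\begin{equation}\label{eq:comp}
\int\ddbar u\wedge\Xi\leq k\int\ddbar\varphi\wedge\Xi.
\end{equation}
To see this, apply Stokes' theorem to $\max\{u,(k+\epsilon)\varphi-c\}$ and let $c\to\infty$ and $\epsilon\to0$.

Take $u=\log|f|$ and $\Xi=\ddbar\varphi$. Then the zero set of a nonzero $f\in A_k(\varphi)$ has area $O(k)$ near a fixed point where $\ddbar\varphi>0$. By Lelong's inequality, $f$ vanishes to order $O(k)$ at this point. This proves (1).

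In (2), the Zariski closure of $F(Y)$ is irreducible, and it has dimension at most $2$ by (1). It contains the closed analytic surface $F(Y)$, so it equals $F(Y)$. The degree bound follows by applying \eqref{eq:comp} twice with $u=\frac12\log(1+\sum|F_j|^2)$.

For (3), take a general fiber of the given finite map. Apply H\"ormander's theorem with a large multiple of $\varphi$ plus a weight with logarithmic poles on this fiber. This gives a holomorphic function with distinct values on the fiber. It lies in $A(\varphi)$ by the mean value inequality, because unit balls have volume bounded from below. Add it to the map.
\end{proof}

\subsection{The ALH$^*$ and ALE cases}

In the ALH$^*$ case, let $F^\circ$ be the embedding of $Y$ given by a basis of $H^0(-3K_{\overline Y})$ divided by $S^3$. Then $\log\|F^\circ\|=\frac32t+O(1)$. If $T$ is the value of $t$ on $\mu_R^{-1}(\p U)$, then $F:=e^{-3T/2}F^\circ$ satisfies \eqref{eq:poly} for large $R$.

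In the ALE case, let $\varphi$ be a strictly psh function that equals $\log r+r^{-1}$ near infinity. It has finite mass, and $\ddbar\varphi\geq cr^{-3}\omega$. A homogeneous $\Gamma$-invariant polynomial $Q$ of degree $d$ satisfies $|\db Q|=O(r^{d-5})$. H\"ormander's theorem with the weight $2d\varphi$ and elliptic estimates give a holomorphic function $\widetilde Q=Q+O(r^{d-2})$. Generators of the invariant ring give a proper map. So, by Lemma \ref{l:alg}, there is a proper and generically injective map $F^\circ$ with components in $A(\varphi)$.

The set $(1-\epsilon)\overline U_a$ is polynomially convex in $\C^2/\Gamma$, because its preimage in $\C^2$ is convex and we can take symmetric functions over $\Gamma$. So there are finitely many invariant polynomials satisfying the analog of \eqref{eq:poly} on $\cC$, and the same ones work for all nearby $a$. Cover the parameter ball by finitely many such neighborhoods. Choose continuous functions $0\leq\lambda_i(a)\leq1$ supported in them with $\max_i\lambda_i(a)=1$, and multiply the $i$-th set of polynomials by $\lambda_i(a)$. Replace each homogeneous term $Q$ by $R^{-d}\widetilde Q$, and add the components of a tiny multiple of $F^\circ$. The resulting map $F_a$ satisfies \eqref{eq:poly} for large $R$, and its complexity is bounded by Lemma \ref{l:alg}.

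\subsection{The ALF case}

In type $A$, the surface $Y$ is $\{\Xi_+\Xi_-=\prod(w-w_j)\}\subset\C^3$, where
\[
\log|\Xi_\pm|=\pm x+\tfrac12\sum\log(|\bx-\bx_j|\pm x);
\]
see \cite{LeBrun}. We put $z:=w^2$ and $F^\circ:=(w,\Xi_+,\Xi_-)$. In type $D$ we need substitutes for these functions.

\begin{lemma}\label{l:ALF}
In type $D$ there are holomorphic functions $z$ and $\Xi$ on $Y$ such that
\[
z=w^2+O(r^{-1/2}),\qquad \log|\Xi|\leq|x|+O(\log r),
\]
and such that $\log|\Xi|=|x|+O(\log r)$ near infinity in $\{|x|\geq cr\}$ for every $c>0$. These two functions and the components of a proper generically injective map $F^\circ$ lie in $A(\varphi)$ for some $\varphi$ as in Lemma \ref{l:alg}.
\end{lemma}

\begin{proof}
We have $\Delta(w^2)=O(r^{-3})$. The Green function of $Y$ is $O(d^{-1})$ at distances $d\geq1$, so there is a harmonic function $z=w^2+O(r^{-1/2})$. Then $\db z$ is a harmonic $1$-form that decays at infinity. By the Bochner formula it vanishes.

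On the double cover of the model end, put $\xi_\pm:=\pm x+\frac m2\log(r\pm x)$. Away from a half-axis, $\xi_\pm=\log|\Xi_\pm|$ for a $J_0$-holomorphic function $\Xi_\pm$, and we may assume that the involution exchanges $\Xi_+$ and $\Xi_-$. Let $\chi_\pm$ be a function of $\pm x/r$ that is $1$ for $\pm x\geq-r/4$ and $0$ for $\pm x\leq-r/2$. Choose a convex function $h$ with $h(-\infty)=0$ and $\int h''=1$, such that $h''(s)$ is comparable to $(1+s)^{-5/2}$ for $s\geq0$ and to $(1-s)^{-4}$ for $s\leq0$. Then $h(s)=\max\{s,0\}+O(1)$. Near infinity define
\[
\varphi_0:=\sum\nolimits_\pm\chi_\pm h(\xi_\pm),\qquad \varphi:=\varphi_0+\tfrac14\left(\log(1+|w|^2)+(1+|w|^2)^{-1/4}\right).
\]
Since $J-J_0=O(r^{-3})$ and the cutoff terms are $O(r^{-4})$,
\begin{equation}\label{eq:ALFhess}
\ddbar\varphi=\sum\nolimits_\pm\chi_\pm h''(\xi_\pm)\,i\p\xi_\pm\wedge\db\xi_\pm+b(w)\,i\,dw\wedge d\bar w+O(r^{-3}),
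\end{equation}
where $b(w)$ is comparable to $(1+|w|)^{-5/2}$. For one choice of sign we have $\chi_\pm=1$ and $-C\log r\leq\xi_\pm\leq2r$. Hence $\ddbar\varphi\geq cr^{-5/2}\omega$ near infinity. We extend $\varphi$ to a strictly psh function on $Y$.

All products of two terms in \eqref{eq:ALFhess} are integrable. For the product of the two $h''$ terms, use $(\xi_+,\xi_-)$ as coordinates and note that $\xi_++\xi_-=m\log|w|$. So $\varphi$ has finite mass. Also, $\log r\leq C\varphi$ near infinity.

Let $f_0:=\chi_+\Xi_++\chi_-\Xi_-$, cut off near the compact part. Then $|\db f_0|\leq Cr^{-3}e^{\varphi_0}$, and $r^{-6+5/2}$ is integrable on $Y$. H\"ormander's theorem with the weight $2\varphi$ gives a holomorphic function $\Xi$ with
\[
\int|\Xi-f_0|^2e^{-2\varphi_0}r^{-1}<\infty.
\]
The mean value inequality on unit balls gives $|\Xi|\leq Cre^{\varphi_0}$, which is the claimed upper bound.

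Next consider a ball of radius $cr/10$ about a point with $x\geq cr$. The function $\Xi/\Xi_+-1$ has mean square $O(r^{-2})$ on this ball. Moreover, $\db(\Xi/\Xi_+)=-(\Xi/\Xi_+)\,\db\log\Xi_+$, and $\db\log\Xi_+=O(r^{-3})$ with derivatives. Elliptic estimates on the rescaled universal cover show that $\Xi/\Xi_+\to1$. This is the lower bound. In particular $(z,\Xi)$ is proper, and Lemma \ref{l:alg}(3) gives $F^\circ$.
\end{proof}

In both types, the Hamiltonian vector field of $z$ with respect to the holomorphic symplectic form is $O(r)$, so it is complete. Its flow consists of biholomorphisms of $Y$ that preserve $z$. On the local model the vector field is a nonzero multiple of $w\,\p_\zeta$. So for a suitable complex time, depending continuously on $a$, we get a biholomorphism $\varrho_a$ such that
\[
\mu_R\circ\varrho_a=\Big(x+\frac{\Re(a_2w)}{1+a_1},\,w\Big)\circ\mu_R+o(1)
\]
uniformly on each $B_\rho$ as $R\to\infty$. In type $A$ we let the components of $F_a$ be
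\[
\exp\Big(-R\,\frac{\pi/2\mp a_0}{1+a_1}\Big)\,\Xi_\pm\circ\varrho_a,\qquad \left(\tfrac12Q_a(w/R)\right)^{2N},
\]
together with a tiny multiple of $F^\circ\circ\varrho_a$. In type $D$ we replace $\Xi_\pm$ by $\Xi$. We also read the second function, which is then a polynomial in $w^2$, as a polynomial in $z$.

If $N$ is large in terms of $\epsilon$, then \eqref{eq:poly} holds for large $R$. The map $F_a$ has the same image as $F_a\circ\varrho_a^{-1}$, whose components lie in a fixed finite-dimensional space of regular functions. So the complexity is bounded.

\subsection{The ALG and ALG$^*$ cases}

Here the relevant functions are close to monomials in $e^{\zeta_1},e^{\zeta_2}$. We select them by means of convex $1$-homogeneous functions of $(x_1,x_2)$, which we call \emph{gauges}. Each gauge $G$ comes with linear coordinates $x'=\Phi x$ in which it is a small $C^\infty$ perturbation of $|x'|$ on the unit circle.

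In the ALG case we use $G=r(1+a(\theta))$ and fixed Euclidean coordinates $x'$. Then $U_a$ is a sublevel set of $G$. In the ALG$^*$ case, for $0<\lambda\leq\lambda_0\ll1$ and $s\in\R$, we use
\begin{equation}\label{eq:gauge}
x'=(x_1,\lambda(x_2+sx_1)),\qquad G_{\lambda,s}:=\left((x_1')^2+(x_2'+\lambda\nu\chi x_1')^2\right)^{1/2}.
\end{equation}
Here $\chi$ is a fixed function of the polar angle of $x'$ that is $0$ near the positive $x_2'$-axis and $1$ near the negative one. This formula is compatible with the gluing of the two sides of the half-plane. We extend gauges to $Y$ by bounded values on the compact part.

Let $T$ be large and assume that
\begin{equation}\label{eq:adm}
\|\Phi\|+\|\Phi^{-1}\|\leq(\log T)^3.
\end{equation}
Let $\hat\omega$ be the flat metric with orthonormal coordinates $\zeta'=\Phi\zeta$. On $\{G\geq T/8\}$, comparing $\hat\omega$ and its derivatives with $\omega$ costs only powers of $\log G$. So for some fixed $\eta\in(0,1)$,
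\begin{equation}\label{eq:Jerr}
|\nabla^j_{\hat\omega}(J-J_0)|_{\hat\omega}\leq C_jG^{-\eta-j}.
\end{equation}
All constants in this subsection are independent of the gauge.

Define $h$ by $h(s)=0$ for $s\leq\frac14$ and $h'(s)=c\exp(-(s-\frac14)^{-\eta/2})$ for $s>\frac14$, with $c$ chosen so that $h'(1)=1$. Put
\[
W:=T\,h(G/T).
\]
For the complex structure $J_0$, the form $\ddbar G+T^{\eta/2}G^{-1-\eta/2}\,i\p G\wedge\db G$ is at least $cT^{\eta/2}G^{-1-\eta/2}\hat\omega$. By \eqref{eq:Jerr}, the same is true for $J$. Since $h''(s)\geq cs^{-1-\eta/2}h'(s)$, we get
\begin{equation}\label{eq:Wpsh}
\ddbar W\geq c\,h'(G/T)\,T^{\eta/2}G^{-1-\eta/2}\hat\omega.
\end{equation}
Thus $W$ is a psh exhaustion of $Y$ with linear growth in $G$.

We have $|dW|\leq C$ and $|\ddbar W|\leq C/G$ near infinity, and $\{G=t\}$ has $\hat\omega$-volume $O(t|\det\Phi|)$. By Stokes' theorem,
\begin{equation}\label{eq:mass}
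\int_Y(\ddbar W)^2\leq C|\det\Phi|.
\end{equation}
In the ALG$^*$ case $\det\Phi=\lambda$, so this bound is independent of the shear $s$. This will be essential.

Fix $y$ with $G(y)=T$, and consider the tube $\{|x'-x'(y)|<T/10\}$. The function $T^{-2}|x'-x'(y)|^2$ is strictly psh on it. Solve $\db v_j=\db\zeta_j$ with this weight and apply elliptic estimates on the universal cover. We obtain $J$-holomorphic functions $\tilde\zeta_j=\zeta_j-v_j$, with $v_j$ single-valued and
\begin{equation}\label{eq:vj}
|v_j|+T|\nabla v_j|\leq T^{1-\eta/2}
\end{equation}
on the tube of radius $T/15$. For $\ell=\ell_1x_1+\ell_2x_2$ with $\ell_j\in\mathbb Z$, put
\[
e_\ell:=\exp\sum\ell_j(\tilde\zeta_j-\tilde\zeta_j(y)).
\]
Let $\chi_y$ be a cutoff function that is $1$ on the tube of radius $T/40$ and is supported in the tube of radius $T/20$.

\begin{lemma}\label{l:peak}
Fix $C_0\geq1$. Let $k$ be large in terms of $C_0$, and let $T$ be large in terms of $k$. Assume \eqref{eq:adm}, and let $\ell$ be an integral linear function with $|\ell-k\,dG(y)|\leq C_0$ in the coordinates $x'$. Then there is an $f_\ell\in A_{Ck}(G)$ such that, on $\{G\leq2T\}$,
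\[
|f_\ell-\chi_ye_\ell|\leq e^{k(W-W(y))-2T},\qquad |\chi_ye_\ell|\leq e^{k(W-W(y))+2C_0T}.
\]
\end{lemma}

\begin{proof}
On the tube, $W$ is a convex function of $x'$ with Hessian at least $c/T$, and $dW(y)=dG(y)$. Using \eqref{eq:vj}, we get
\[
\log|e_\ell|-k(W-W(y))\leq C_0|x'-x'(y)|-ckT^{-1}|x'-x'(y)|^2+o(T).
\]
This gives the second inequality. For $k$ large, it also shows that the left-hand side is at most $-3T$ within distance $1$ of the support of $d\chi_y$.

By \eqref{eq:Wpsh} and H\"ormander's theorem, there is a holomorphic function $f_\ell$ with
\[
\int|f_\ell-\chi_ye_\ell|^2e^{-2k(W-W(y))}\leq e^{-6T+o(T)}.
\]
Now use the mean value inequality on unit balls. Apply it to $f_\ell$ near the support of $d\chi_y$, and to the holomorphic function $f_\ell-\chi_ye_\ell$ elsewhere. Unit balls have volume at least $cr^{-4}$, and $W$ oscillates on them by at most a power of $\log(G+T)$. This gives the first inequality and the growth bound at infinity.
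\end{proof}

In particular, if $k$ is also large in terms of $\epsilon$, then
\begin{equation}\label{eq:peak}
|f_\ell(y)|\geq e^T\sup\nolimits_{\{G\leq(1-\epsilon/4)T\}}|f_\ell|,\qquad f_\ell(y)\neq0.
\end{equation}

Call a gauge \emph{regular} if it is one of the ALG gauges or is of the form $G_{\lambda_0,s}$. For such a gauge, the integral linear functions have a basis $\ell',\ell''$ of uniformly bounded length in the coordinates $x'$. In the ALG$^*$ case we take $x_1$ and $x_2+\lfloor s\rfloor x_1$. So, with a uniform $C_0$, a suitable $\ell$ exists at every point $y$.

\begin{lemma}\label{l:basis}
For $k\geq k_0$ and every regular gauge $G$, a basis of $A_k(G)$ defines a map of complexity at most $D(k)$. The numbers $k_0$ and $D(k)$ do not depend on $G$.
\end{lemma}

\begin{proof}
The space $A_k(G)$ is finite-dimensional by Lemma \ref{l:alg}(1) applied to $W$. For a fixed gauge, \eqref{eq:adm} holds for all large $T$. So the map is proper by \eqref{eq:peak}.

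Suppose that $y$ and $y'$ have the same image, with $G(y')\leq G(y)=T$ and $T$ large. Apply Lemma \ref{l:peak} at $y$ to $\ell$, $\ell+\ell'$ and $\ell+\ell''$. All three functions $\chi_ye_\bullet$ are then $1+O(e^{-2T})$ at $y'$. Taking quotients, we see that $y'$ lies in the tube and that $e_{\ell'}(y')$ and $e_{\ell''}(y')$ are $1+O(e^{-2T})$. By \eqref{eq:vj}, $\tilde\zeta$ is a bi-Lipschitz map from the tube to $\C^2/2\pi i\mathbb Z^2$. So $d(y,y')\leq e^{-T}$. But on a ball of radius $T^{-1}$ about $y$, the map $(f_{\ell+\ell'}/f_\ell,f_{\ell+\ell''}/f_\ell)$ is exponentially $C^1$ close to $(e_{\ell'},e_{\ell''})$, and is therefore injective. Hence $y'=y$, and the map is generically injective.

The degree is uniformly bounded by Lemma \ref{l:alg}(2) and \eqref{eq:mass}. So is the number of components, because they are linearly independent and an irreducible surface of degree $d$ spans an affine space of dimension at most $d+1$.
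\end{proof}

We can now finish the proof of Proposition \ref{p:poly}. Fix $a$ and a large $R$, and put
\[
K:=\mu_R^{-1}((1-\tfrac\epsilon2)\overline U_a),\qquad K':=\mu_R^{-1}(2U_a\setminus(1+\tfrac\epsilon2)U_a).
\]
In the ALG case let $G$ be the gauge of $U_a$. In the ALG$^*$ case let $G:=G_{\lambda_0,s}$, where $s:=a_2\Lambda$ and $\Lambda:=\frac\nu\pi\log R$.

\begin{claim}\label{c:sep}
There is a $k=k(\epsilon)$ such that, for $R$ large, every $y\in K'$ admits a nonzero $f\in A_k(G)$ with $|f(y)|\geq R\sup_K|f|$.
\end{claim}

\noindent\emph{Proof of Claim \ref{c:sep}.} In the ALG case this is \eqref{eq:peak}. In the ALG$^*$ case, let $(p_1,p_2)$ be the components of $\mu_R$. By \eqref{eq:zeta}, uniformly on bounded subsets of $\cC$,
\[
x_1=R\Lambda^{-1/2}(p_1+o(1)),\qquad x_2=R\Lambda^{1/2}(p_2+o(1)).
\]
Therefore
\[
G_{\lambda_0,s}=\lambda_0R\Lambda^{1/2}(|p_2+a_2p_1|+o(1)),\qquad G_{\Lambda^{-2},s}=R\Lambda^{-1/2}(|p_1|+o(1)).
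\]
Both gauges satisfy \eqref{eq:adm}. A point $y\in K'$ violates one of the two inequalities that define the parallelogram $(1+\frac\epsilon2)U_a$. If it violates the one for $|p_2+a_2p_1|$, then \eqref{eq:peak} applies to $G_{\lambda_0,s}$. If it violates the one for $|p_1|$, then we use $G_{\Lambda^{-2},s}$. In the coordinates $x'$ of this gauge we have $dG_{\Lambda^{-2},s}(y)=dx_1+o(1)$, so Lemma \ref{l:peak} and \eqref{eq:peak} apply with $\ell=kx_1$. Since $G_{\Lambda^{-2},s}\leq CG_{\lambda_0,s}$, the resulting function lies in $A_{Ck}(G)$.\hfill$\Box$

\smallskip
Give $A_k(G)$ the norm $\sup_K|\cdot|$. Choose an Auerbach basis, i.e., a basis of unit vectors whose dual basis also consists of unit vectors, and let $F^{(a)}$ be one half of the associated map. Then $\|F^{(a)}\|\leq\frac12$ on $K$, and $\|F^{(a)}\|\geq R/2D(k)$ on $K'$. So for large $R$, the map $F^{(a)}$ satisfies \eqref{eq:poly} for all parameters near $a$.

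To obtain continuity in $a$, cover the parameter ball, which has dimension at most $2$, by open sets of diameter at most $1/\log R$, with at most three of them meeting at any point. Choose points $a^i$ in them, and continuous functions $0\leq\lambda_i\leq1$ supported in them with $\max_i\lambda_i=1$. Put
\[
F_a:=\big(\lambda_i(a)F^{(a^i)}\big)_i.
\]
This satisfies \eqref{eq:poly} and is proper and generically injective. At most three blocks are nonzero, and their shears $s$ differ by $O(1)$. So all components lie in $A_{Ck}(G)$ for a single regular gauge $G$. By Lemma \ref{l:alg}(2) and \eqref{eq:mass}, the complexity is bounded independently of $R$. Proposition \ref{p:poly} is proved.\hfill$\Box$

\section{The K\"ahler-Einstein potentials at the largest scale}\label{s:top}

\subsection{The approximate potentials}

Let $\chi_0$ be a fixed cutoff function on $Y$ that vanishes on the compact part and equals $1$ near infinity. On $\mu_R^{-1}(U_a)$ define
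\[
\psi^\circ_{a,R}:=R^{-2}\phi_R+\chi_0\cdot(\Psi_a-q)\circ\mu_R,\qquad E_{a,R}:=\log\frac{(\ddbar\psi^\circ_{a,R})^2}{\omega_R^2}-\psi^\circ_{a,R}.
\]
Write $\rho:=r/R$. Over a fixed neighborhood of $o$, Lemma \ref{l:model} gives $\ddbar\psi^\circ_{a,R}=\omega_R+O(\rho^2)$ with scale-invariant derivative bounds. Lemma \ref{l:pot} gives $|\psi^\circ_{a,R}|+\rho|\nabla\psi^\circ_{a,R}|_{\omega_R}\leq C\rho$. Hence $E_{a,R}$ satisfies the same bound.

Away from $o$, (A) and Lemma \ref{l:pot} show that $\psi^\circ_{a,R}$ converges smoothly to $\Psi_a$ on local covers. Thus, over every compact subset of $U_a$ and as $R\to\infty$, the form $\ddbar\psi^\circ_{a,R}$ is K\"ahler and
\begin{equation}\label{eq:Ea}
|E_{a,R}|\leq C|a|+o(1),\qquad |\p\psi^\circ_{a,R}|_{\ddbar\psi^\circ_{a,R}}\leq C.
\end{equation}
Here $C$ does not depend on the compact set. For $a=0$ we abbreviate $\psi^\circ:=\psi^\circ_{0,R}$, $\omega^\circ:=\ddbar\psi^\circ$ and $E:=E_{0,R}$. The model error vanishes in this case. Combining the estimates near $o$ and away from $o$, we get
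\begin{equation}\label{eq:E}
|E|+\rho|\nabla E|_{\omega_R}\leq o(1)\,\rho^{1/2}
\end{equation}
uniformly over compact subsets of $U$.

\subsection{The $C^0$ estimate}

\begin{lemma}\label{l:schwarz}
Let $\omega_1$ and $\omega_2=\omega_1+\ddbar u$ be K\"ahler forms on a surface with $\omega_2^2\geq e^{u-c}\omega_1^2$. Let $0\leq\chi\leq1$ be compactly supported, with $|\p\chi|^2_{\omega_1}\leq\varsigma\chi$ and $\Delta_{\omega_1}\chi\geq-\varsigma$ in the barrier sense. Then $u\leq c+12\varsigma$ on $\{\chi=1\}$.
\end{lemma}

\begin{proof}
Put $v:=u-c$. Where $v>0$, the arithmetic-geometric mean inequality gives $\Delta_{\omega_1}v\geq2e^{v/2}-2\geq v^2/4$. At a positive maximum of $\chi v$ we therefore have $0\geq\chi v^2/4-3\varsigma v$.
\end{proof}

Given the maps of Proposition \ref{p:poly} and a small $\delta>0$, we put
\[
\psi_a:=\log\left(\omega_{F_{\delta a}}^2/\omega_R^2\right)\qquad(|a|\leq1).
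\]
Since $\omega$ is Ricci-flat, $\omega_{F_{\delta a}}=\ddbar\psi_a$. By Proposition \ref{p:close}(2), $\psi_a$ depends continuously on $a$.

\begin{proposition}\label{p:top}
There is a $C$ such that, for every small $\delta$, the number $\epsilon$ in Proposition \ref{p:poly} can be chosen so that for all $R\geq R_0(\delta)$ and $|a|\leq1$,
\begin{equation}\label{eq:top}
|\psi_a-\psi^\circ_{\delta a,R}|\leq C\delta|a|+\delta^2\quad\text{on}\quad\mu_R^{-1}(\{\Psi_{\delta a}\leq1/\delta\}).
\end{equation}
\end{proposition}

\begin{proof}
For the upper bound, take $M\gg\delta^{-2}$, and take $\epsilon$ so small that $\{\Psi_{\delta a}\leq3M\}\subset(1-\epsilon)U_{\delta a}$. By \eqref{eq:poly}, $\psi_a$ is defined over this set. Apply Lemma \ref{l:schwarz} with $\omega_1=\ddbar\psi^\circ_{\delta a,R}$ and $u=\psi_a-\psi^\circ_{\delta a,R}$. Let $\chi$ be a function of $\psi^\circ_{\delta a,R}/M$ that is $1$ on $(-\infty,1]$ and $0$ on $[2,\infty)$. By \eqref{eq:Ea} we may take $c=C\delta|a|+o(1)$ and $\varsigma=C/M$.

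For the lower bound, let $y$ be a point of the set in \eqref{eq:top}. Let $d(\epsilon)$ be the hyperbolic distance in $\Sigma$ between $\{|z|=2\}$ and $\{|z|=1/\epsilon\}$. It goes to infinity as $\epsilon\to0$. By \eqref{eq:poly} and Proposition \ref{p:close}(1), the $\omega_{F_{\delta a}}$-ball of radius $d(\epsilon)$ about $y$ lies in $\mu_R^{-1}((1+\epsilon)U_{\delta a})$.

Put $R':=(1+2\epsilon)R$. For large $R$, the function $\psi^\circ_{\delta a,R'}$ is strictly psh on this ball. Apply Lemma \ref{l:schwarz} with $\omega_1=\omega_{F_{\delta a}}$ and $u=\psi^\circ_{\delta a,R'}-\psi_a$, and let $\chi$ be a cutoff function of the distance from $y$. By \eqref{eq:Ea} and Laplacian comparison, we may take
\[
c=C\delta|a|+4\log(1+2\epsilon)+o(1),\qquad \varsigma=C/d(\epsilon).
\]
Finally, $|\psi^\circ_{\delta a,R'}-\psi^\circ_{\delta a,R}|\leq C_\delta\epsilon+o(1)$ at $y$. So it suffices to take $\epsilon$ small in terms of $\delta$, and then $R$ large.
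\end{proof}

For each $\delta$ we fix such an $\epsilon$, and hence a bound $D(\delta)$ for the complexity. By increasing $R_0(\delta)$, we may assume that $R_0(\delta)\geq1/\delta$ and that the $o(1)$ in \eqref{eq:E} is at most $\delta^2$ over $\{\Psi\leq1/\delta\}$.

\section{Descent to the bubble and proof of the Main Theorem}\label{s:obstr}

\subsection{A weighted estimate modulo obstructions}

The value of $\psi_a$ at $y_0$ determines the scale of the bubble. We normalize it by setting
\[
\mathsf c_a:=\psi_a(y_0),\qquad u_a:=e^{-\mathsf c_a/2}(\psi_a-\mathsf c_a)-\psi^\circ.
\]
Then $u_a(y_0)=0$ and $\omega^\circ+\ddbar u_a=e^{-\mathsf c_a/2}\omega_{F_{\delta a}}$. Moreover,
\begin{equation}\label{eq:MA}
(\omega^\circ+\ddbar u_a)^2=\exp\left(e^{\mathsf c_a/2}u_a+(e^{\mathsf c_a/2}-1)\psi^\circ-E\right)(\omega^\circ)^2.
\end{equation}
For $\sigma\in[R^{-9/10},\sigma_0]$ define
\[
N(a,\sigma):=\delta^{-1}\sup_{\sigma\leq\rho\leq\sigma_0}\rho^{-9/4}\sup_{B_\rho}|u_a|.
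\]
By \eqref{eq:top}, $|\mathsf c_a|\leq C\delta$, and there is a constant $N_0$, independent of $\delta$ and $R$, such that $N(a,\sigma_0)<N_0$ for all $|a|\leq1$.

In the next two lemmas we consider sequences $\delta_i\to0$, $R_i\geq R_0(\delta_i)$ and $a_i\to a$. We write $\psi_i,u_i,\mathsf c_i$ for the corresponding objects.

\begin{lemma}\label{l:lin}
We have $\delta_i^{-1}u_i-h_a\circ\mu_{R_i}\to0$ uniformly on $B_{\sigma_0}$.
\end{lemma}

\begin{proof}
Put $v_i:=\psi_i-\psi^\circ$, so that
\[
(\omega^\circ+\ddbar v_i)^2=e^{v_i-E}(\omega^\circ)^2.
\]
By \eqref{eq:top}, over every compact subset of $U$,
\[
|\delta_i^{-1}v_i-\dot\Psi_a\circ\mu_{R_i}|\leq C|a|+o(1).
\]
If $\cH=0$, this already gives $v_i=o(\delta_i)$.

Otherwise, Savin's theorem and \eqref{eq:E} bound $\delta_i^{-1}v_i$ in $C^{2,1/2}$ on local covers away from $o$. The fibers of $\mu_{R_i}$ shrink to points, so every subsequential limit is a function $h$ on $U\setminus\{o\}$. It satisfies $Lh=0$ and $|h-\dot\Psi_a|\leq C|a|$. Thus $h=h_a$ by Lemma \ref{l:model}(3). The maximum principle gives
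\[
\sup\nolimits_{B_\rho}|v_i|\leq\sup\nolimits_{\p B_\rho}|v_i|+\sup\nolimits_{B_\rho}|E|.
\]
Since $h_a\to0$ at $o$, the convergence is therefore uniform on all of $B_{\sigma_0}$.

In both cases it follows that $\mathsf c_i=v_i(y_0)=o(\delta_i)$. Hence $u_i=v_i+o(\delta_i)$.
\end{proof}

\begin{lemma}\label{l:apriori}
Suppose that $\sigma_i\in[R_i^{-9/10},\sigma_0]$, $N(a_i,\sigma_i)\leq N_0$ and $P_{\sigma_i}u_i=0$. Then $a=0$ and $N(a_i,\sigma_i)\to0$.
\end{lemma}

\begin{proof}
We pass to subsequences freely. If $\sigma_i\to\sigma>0$, then $P_\sigma h_a=0$ by Lemma \ref{l:lin}. If $\sigma_i\to0$, then $|h_a|\leq N_0r^{9/4}$. In either case $a=0$ by Lemma \ref{l:model}(3). So $u_i=o(\delta_i)$ on $B_{\sigma_0}$.

Suppose that $N(a_i,\sigma_i)\geq c>0$, and let $\rho_i\in[\sigma_i,\sigma_0]$ realize the supremum. Then $\rho_i\to0$, while $\rho_iR_i\to\infty$. We now work at the scale $\rho_iR_i$. Put
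\[
\epsilon_i:=\delta_i\rho_i^{1/4},\qquad v_i:=\frac{u_i}{\delta_i\rho_i^{9/4}},\qquad \omega_i':=\rho_i^{-2}\omega^\circ,\qquad B'_s:=B_{s\rho_i},\qquad s_i:=\sigma_i/\rho_i\leq1.
\]
For every fixed $s$ and large $i$ we have
\begin{equation}\label{eq:vi}
\sup\nolimits_{B_s'}|v_i|\leq N_0\max\{s,s_i\}^{9/4},\qquad \sup\nolimits_{B_1'}|v_i|\geq c,\qquad v_i(y_0)=0.
\end{equation}
Equation \eqref{eq:MA} becomes
\begin{equation}\label{eq:MA2}
(\omega_i'+\epsilon_i\ddbar v_i)^2=\exp\left(e^{\mathsf c_i/2}\rho_i^2\epsilon_iv_i+f_i\right)(\omega_i')^2,\qquad f_i:=(e^{\mathsf c_i/2}-1)\psi^\circ-E.
\end{equation}
By \eqref{eq:E} and the bound on $\psi^\circ$, we have $f_i=O(\delta_i\rho_i^{1/2})=o(\epsilon_i)$ on $B_s'$, and also in $C^1$ on annuli.

By (A), the metrics $\omega_i'$ converge smoothly to $\omega_\cC$ on local covers of annuli. Savin's theorem shows that $v_i$ converges, locally uniformly away from $o$, to a harmonic function $v$ on $\cC\setminus\{o\}$.

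We claim that $v$ is not constant on $\{r=1\}$. The function $b_i:=(\rho_iR_i)^{-2}\phi_0$ is uniformly bounded on $B_1'$, and $\ddbar b_i\geq C^{-1}\omega_i'$. The exponent in \eqref{eq:MA2} is $o(\epsilon_i)$. So, for fixed $\varsigma>0$ and large $i$, the function $v_i+\varsigma b_i$ has no interior maximum in $B_1'$, and $v_i-\varsigma b_i$ has no interior minimum. Together with \eqref{eq:vi}, this gives
\[
c\leq{\rm osc}_{B_1'}v_i\leq{\rm osc}_{\p B_1'}v_i+o(1),
\]
which proves the claim.

In the ALH$^*$ case this is already a contradiction, because $\{r=1\}$ is a point. In the other cases, $v\in\R\oplus\cH$ by \eqref{eq:vi} and (L). If $s_i\to0$, then $|v|\leq N_0r^{9/4}$ everywhere, so $v=0$. If $s_i\to s>0$, then $P_sv=0$, so $v$ is constant. Both contradict the claim.
\end{proof}

\subsection{Killing the obstructions by varying the polyhedron}

\begin{theorem}\label{t:kill}
There is a $\delta>0$ such that, for every $R\geq R_0(\delta)$, some $a$ with $|a|<1$ satisfies $N(a,R^{-9/10})<N_0$.
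\end{theorem}

\begin{proof}
Consider the relatively open set
\[
\mathcal O:=\{(a,\sigma):|a|<1,\ N(a,\sigma)<N_0\}\subset\cH\times[R^{-9/10},\sigma_0]
\]
and the continuous map $(a,\sigma)\mapsto\delta^{-1}P_\sigma u_a\in\cH$ on its closure. By Lemmas \ref{l:lin} and \ref{l:apriori}, we can fix a $\delta$ such that the following two statements hold for all $R\geq R_0(\delta)$. Indeed, otherwise there would be sequences contradicting these lemmas.

First, the map has no zero on the relative boundary of $\mathcal O$. This is because a boundary point has $N(a,\sigma)\leq N_0$, and either $|a|=1$ or $N(a,\sigma)=N_0$.

Second, at $\sigma=\sigma_0$, where the slice of $\mathcal O$ is the whole unit ball, the map is so close to the linear isomorphism $a\mapsto P_{\sigma_0}h_a$ that it has degree $\pm1$.

By the homotopy invariance of the Brouwer degree, the map has degree $\pm1$ on every slice of $\mathcal O$. In particular, the slice at $\sigma=R^{-9/10}$ is not empty. If $\cH=0$, the same argument just says that the continuous function $N(0,\cdot)$ never reaches the value $N_0$.
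\end{proof}

\subsection{Proof of the Main Theorem}\label{ss:final}

We first prove (2). Let $\delta$ and $a=a(R)$ be as in Theorem \ref{t:kill}, and let $R\to\infty$. On the sets $\{r\leq R^{1/10}\}$, which exhaust $Y$, we have
\[
|R^2u_a|\leq N_0\delta R^{2-\frac9{10}\cdot\frac94}=N_0\delta R^{-1/40}\to0.
\]
On compact subsets of $Y$, the metrics $R^2\omega^\circ$ converge smoothly to $\omega$, while $\psi^\circ$ and $E$ converge smoothly to zero. Apply Savin's theorem and Schauder estimates to \eqref{eq:MA}, rescaled by $R^2$. We obtain
\[
R^2e^{-\mathsf c_a/2}\,\omega_{F_{\delta a}}=R^2\omega^\circ+\ddbar(R^2u_a)\longrightarrow\omega\quad\text{in }C^\infty_{loc}(Y).
\]
The scaling factors go to infinity, and the complexity of the maps $F_{\delta a}$ is at most $D(\delta)$.

Do this for each of $Y_1,\ldots,Y_n$. Proposition \ref{p:close}(3) and a diagonal argument give a sequence of compact K\"ahler-Einstein surfaces with bounded $K^2$ of which every $Y_j$ is a bubble. These surfaces belong to finitely many deformation classes \cite{Gieseker}. So, after passing to a subsequence, they are all diffeomorphic.

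It remains to prove (1). A bubble is Ricci-flat because $\lambda_i\to\infty$. By Noether's inequality, the Euler numbers of the $X_i$ are bounded in terms of $K_{X_i}^2$. By the Chern-Gauss-Bonnet formula for Einstein metrics, so are the scale-invariant integrals $\int|{\rm Rm}|^2$. Hence the curvature of the bubble is in $L^2$.

Finally, $[\omega_i]=2\pi c_1(K_{X_i})$. So the integral of $\lambda_i\omega_i$ over the image of any integral $2$-cycle of $Y$ lies in $2\pi\lambda_i\mathbb Z$. These integrals converge and $\lambda_i\to\infty$, so they are eventually zero. Thus all periods of $\omega$ vanish, and $\omega$ is exact.\hfill$\Box$

\begin{thebibliography}{99}
\bibitem{And} M. Anderson, \emph{Ricci curvature bounds and Einstein metrics on compact manifolds}, J. Amer. Math. Soc. {\bf 2} (1989), 455--490.
\bibitem{Aubin} T. Aubin, \emph{\'Equations du type Monge-Amp\`ere sur les vari\'et\'es k\"ahl\'eriennes compactes}, Bull. Sci. Math. {\bf 102} (1978), 63--95.
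\bibitem{BKN} S. Bando, A. Kasue, H. Nakajima, \emph{On a construction of coordinates at infinity on manifolds with fast curvature decay and maximal volume growth}, Invent. Math. {\bf 97} (1989), 313--349.
\bibitem{BG} O. Biquard, H. Guenancia, \emph{Degenerating K\"ahler-Einstein cones, locally symmetric cusps, and the Tian-Yau metric}, Invent. Math. {\bf 230} (2022), 1101--1163.
\bibitem{BR} O. Biquard, Y. Rollin, \emph{Smoothing singular constant scalar curvature K\"ahler surfaces and minimal Lagrangians}, Adv. Math. {\bf 285} (2015), 980--1024.
\bibitem{CC2} G. Chen, X. Chen, \emph{Gravitational instantons with faster than quadratic curvature decay (II)}, J. Reine Angew. Math. {\bf 756} (2019), 259--284.
\bibitem{CV} G. Chen, J. Viaclovsky, \emph{Gravitational instantons with quadratic volume growth}, arXiv:2110.06498.
\bibitem{CVZ} G. Chen, J. Viaclovsky, R. Zhang, \emph{Collapsing Ricci-flat metrics on elliptic K3 surfaces}, arXiv:1910.11321.
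\bibitem{CY} S.-Y. Cheng, S.-T. Yau, \emph{Differential equations on Riemannian manifolds and their geometric applications}, Comm. Pure Appl. Math. {\bf 28} (1975), 333--354.
\bibitem{CS} S.-K. Chiu, G. Sz\'ekelyhidi, \emph{Higher regularity for singular K\"ahler-Einstein metrics}, arXiv:2202.11083.
\bibitem{DFS} V. Datar, X. Fu, J. Song, \emph{K\"ahler-Einstein metric near an isolated log canonical singularity}, J. Reine Angew. Math. {\bf 797} (2023), 79--116.
\bibitem{Dem85} J.-P. Demailly, \emph{Mesures de Monge-Amp\`ere et caract\'erisation g\'eom\'etrique des vari\'et\'es alg\'ebriques affines}, M\'em. Soc. Math. France {\bf 19} (1985).
\bibitem{Dem} J.-P. Demailly, \emph{Complex analytic and differential geometry}, online book, 2012.
\bibitem{Foscolo} L. Foscolo, \emph{ALF gravitational instantons and collapsing Ricci-flat metrics on the K3 surface}, J. Differ. Geom. {\bf 112} (2019), 79--120.
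\bibitem{FHJ} X. Fu, H.-J. Hein, X. Jiang, \emph{A continuous cusp closing process for negative K\"ahler-Einstein metrics}, arXiv:2401.11468.
\bibitem{FH} W. Fulton, J. Hansen, \emph{A connectedness theorem for projective varieties, with applications to intersections and singularities of mappings}, Ann. of Math. {\bf 110} (1979), 159--166.
\bibitem{Gieseker} D. Gieseker, \emph{Global moduli for surfaces of general type}, Invent. Math. {\bf 43} (1977), 233--282.
\bibitem{Hein} H.-J. Hein, \emph{Gravitational instantons from rational elliptic surfaces}, J. Amer. Math. Soc. {\bf 25} (2012), 355--393.
\bibitem{HSVZ} H.-J. Hein, S. Sun, J. Viaclovsky, R. Zhang, \emph{Nilpotent structures and collapsing Ricci-flat metrics on the K3 surface}, J. Amer. Math. Soc. {\bf 35} (2022), 123--209.
\bibitem{HSVZ2} H.-J. Hein, S. Sun, J. Viaclovsky, R. Zhang, \emph{Asymptotically Calabi metrics and weak Fano manifolds}, arXiv:2111.09287.
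\bibitem{LeBrun} C. LeBrun, \emph{Complete Ricci-flat K\"ahler metrics on $\C^n$ need not be flat}, Proc. Sympos. Pure Math. {\bf 52}, Part 2 (1991), 297--304.
\bibitem{LLL} C.-H. Lee, C. Li, W. Liu, \emph{Fillings of complete K\"ahler-Einstein metrics}, arXiv:2612.12428.
\bibitem{LLV} M. Li, H. Liu, J. Viaclovsky, \emph{Cusp formation and Tian-Yau bubbles for Cheng-Yau metrics}, arXiv:2612.16761.
\bibitem{Mandel} H. Mandel, \emph{Degenerations of negative K\"ahler-Einstein surfaces}, J. Lond. Math. Soc. {\bf 109} (2024), Paper e12818.
\bibitem{Minerbe} V. Minerbe, \emph{Rigidity for multi-Taub-NUT metrics}, J. Reine Angew. Math. {\bf 656} (2011), 47--58.
\bibitem{Savin} O. Savin, \emph{Small perturbation solutions for elliptic equations}, Comm. Part. Differ. Eq. {\bf 32} (2007), 557--578.
\bibitem{SZ} S. Sun, R. Zhang, \emph{Collapsing geometry of hyperk\"ahler $4$-manifolds and applications}, arXiv:2108.12991.
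\bibitem{Sz} G. Sz\'ekelyhidi, \emph{Uniqueness of some Calabi-Yau metrics on $\C^n$}, Geom. Funct. Anal. {\bf 30} (2020), 1152--1182.
\bibitem{TY} G. Tian, S.-T. Yau, \emph{Complete K\"ahler manifolds with zero Ricci curvature, I}, J. Amer. Math. Soc. {\bf 3} (1990), 579--609.
\bibitem{YauS} S.-T. Yau, \emph{A general Schwarz lemma for K\"ahler manifolds}, Amer. J. Math. {\bf 100} (1978), 197--203.
\bibitem{Yau} S.-T. Yau, \emph{On the Ricci curvature of a compact K\"ahler manifold and the complex Monge-Amp\`ere equation, I}, Comm. Pure Appl. Math. {\bf 31} (1978), 339--411.
\end{thebibliography}

\end{document}
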